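\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\begin{document}

\title[Non-uniqueness for the cubic fourth-order NLS]
{Multivalued wave operators and non-uniqueness for the cubic fourth-order Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The defocusing equation
$$i\partial_tu+\Delta^2u+|u|^2u=0$$
on $\mathbb{R}^n$ is globally well-posed in $H^2$ when $n\le 8$, and its wave operators are homeomorphisms of $H^2$ when $5\le n\le 8$. We prove that uniqueness breaks down on both sides of this range. When $n=3$, there is a dense set of free waves, each of which is the asymptote of a continuum of smooth global solutions. In particular the wave operators are multivalued. When $n\ge 9$, there is a dense set of finite-energy data, each of which gives rise to a continuum of solutions that are smooth for $t>0$ and conserve mass and energy.
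\end{abstract}

\maketitle

\section{Introduction}

Schr\"odinger equations with fourth-order dispersion go back to the work of Karpman and Shagalov \cite{KarSha} in nonlinear optics. The basic model is the cubic defocusing equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta^2u+|u|^2u=0,\qquad u:I\times\mathbb{R}^n\to\mathbb{C}.
\end{equation}
Its scaling leaves the $\dot H^{s_c}$-norm invariant, where $s_c=(n-4)/2$. Pausader \cite{Pau} showed that \eqref{NLS} is globally well-posed in $H^2$ for $n\le 8$, and that norm inflation occurs for $n\ge 9$. For $5\le n\le 8$ he also showed that every $u^+\in H^2$ determines exactly one solution with
\begin{equation}\label{Scat}
\Vert u(t)-e^{it\Delta^2}u^+\Vert_{H^2}\to 0\quad\hbox{as }t\to+\infty ,
\end{equation}
and that the wave operator $u^+\mapsto u(0)$ is a homeomorphism of $H^2$. For other powers, see Miao, Xu and Zhao \cite{MXZ} and Pausader and Shao \cite{PauSha}.

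\medskip Two uniqueness questions remain. When $n\le3$ the mass is supercritical at large scales, and one asks whether a solution is determined by its final state. When $n\ge9$ the energy is supercritical at small scales, and one asks whether a finite-energy solution is determined by its initial data. Norm inflation leaves this undecided. We answer the first question in the negative for $n=3$, and the second in the negative for all $n\ge9$.

\begin{theorem}\label{ThmF}
Let $n=3$. For every $u^+$ in a dense subset of $H^2$, there are pairwise distinct solutions $u^\alpha$, $\alpha\in[0,1]$, of \eqref{NLS} which belong to $C(\mathbb{R},H^j)$ for all $j$ and which all satisfy \eqref{Scat}.
\end{theorem}

\begin{theorem}\label{ThmC}
Let $n\ge5$ and $0\le s<s_c$. For every $u_0$ in a dense subset of $H^s$, there are $T>0$ and solutions $u^\alpha$, $\alpha\in[0,1]$, of \eqref{NLS} with $u^\alpha(0)=u_0$, no two of which agree on a neighborhood of $t=0$. They conserve mass and satisfy
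$$u^\alpha\in C([0,T],H^s)\cap C^\infty((0,T]\times\mathbb{R}^n),\qquad |u^\alpha|^2u^\alpha\in L^1([0,T],H^s),$$
and $\Vert u^\alpha(t)\Vert_{L^\infty}\lesssim t^{-1/2}$. If $n\ge9$ and $s\ge2$, the set of data is dense in $H^s\cap L^4$, and the solutions belong to $C([0,T],H^s\cap L^4)$ and conserve energy.
\end{theorem}

In both theorems the data can be arbitrarily small. The exponent $s_c$ in Theorem \ref{ThmC} cannot be increased: for $s>s_c$, Strichartz estimates put such solutions in $L^2([0,T],L^\infty)$, where Gronwall's lemma gives uniqueness. The bound $t^{-1/2}$ misses this class by a logarithm.

\medskip Both questions have a long history for the second-order equation. For short-range powers below the mass-critical one, Nakanishi \cite{Nak} constructed by compactness a solution with any prescribed final state in $L^2$ or $H^1$, and left uniqueness open. Murphy \cite{Mur} and Nakanishi and Yamamoto \cite{NakYam} obtained uniqueness, in auxiliary spaces, for randomized final states. To our knowledge, Theorem \ref{ThmF} is the first example of non-uniqueness in the final state problem for a defocusing Schr\"odinger equation with a short-range power nonlinearity.

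In the energy-supercritical case global weak solutions exist, see Ginibre and Velo \cite{GinVel}. Struwe \cite{Str} proved weak-strong uniqueness, and Chen, Holmer and Shen \cite{CHS} recently proved uniqueness of weak solutions at the energy-critical power. The known negative results for finite-energy solutions concern instability \cite{AlaCar,CCT} and blow-up \cite{BCGS,MRRS}. Non-uniqueness was obtained by Christ \cite{Chr}, and recently by Peng \cite{Pen} and, for waves, by Qu and Zhang \cite{QuZha}, for generalized solutions of very low regularity.

\medskip The two theorems come from one construction. Two beams, which we call pumps, cross at each of infinitely many scales. A weak third beam, the signal, passes through the crossing and generates by four-wave resonance a much stronger fourth beam. This beam is the signal of the next scale. A signal of size zero at the far end of the chain can thus reach any given scale with positive size. For Theorem \ref{ThmC} the chain starts at $t=0$ and infinite frequency. For Theorem \ref{ThmF} it runs backward from $t=+\infty$ and zero frequency.

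Several ideas are borrowed. The principle that a self-similar instability produces non-uniqueness comes from fluid mechanics, see Jia and \v Sver\'ak \cite{JiaSve}, Vishik \cite{Vis}, and Albritton, Bru\'e and Colombo \cite{ABC}. Palasek \cite{Pal} obtained non-uniqueness for a dyadic model made of a chain of amplifiers. Chains of resonant quadruples were used on the torus in \cite{CKSTT}. We rely on multiphase geometric optics as in Carles, Dumas and Sparber \cite{CDS}, on approximate solutions of very high order as in Grenier \cite{Gre}, and on the use of a quadratic phase to force decay as in Cazenave and Weissler \cite{CazWei}.

\medskip The paper proceeds as follows. Section \ref{Sec-Not} sets the notations. Section \ref{Sec-Prel} reduces the problem to the construction of approximate solutions. We place the beams in Section \ref{Sec-Beams}, and prove in Section \ref{Sec-Amp} that the chain amplifies. Section \ref{Sec-WKB} describes the crossings to all orders, and Section \ref{Sec-Out} follows the beams that leave them. The theorems are proved in Section \ref{Sec-Proof}.

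\medskip As a remark, our method does not cover the final state problem for $n=2$. We also do not decide whether every $H^2$-solution satisfies \eqref{Scat} when $n=3$, or whether Schwartz data can blow up in every dimension $n\ge9$.

\section{Notations}\label{Sec-Not}

We write $F(u)=|u|^2u$ and $\omega(\xi)=|\xi|^4$. The mass is $\int|u|^2$ and the energy is $\int\frac12|\Delta u|^2+\frac14|u|^4$. Solutions are understood in the sense of Duhamel's formula. We treat the two problems together, and call (F) the setting of Theorem \ref{ThmF} and (C) that of Theorem \ref{ThmC}.

Let $\lambda$ be a large number. We set $\ell=\lambda^{5/4}$ in case (F), and $\ell=\lambda^{1-\eta}$ with $\eta=(s_c-s)/n<1/2$ in case (C). The stages of the construction are indexed by the integers $k\le-k_0$ in case (F) and $k\ge k_0$ in case (C), where $k_0$ is large. We denote by $k'$ the neighbor of $k$ with $|k'|=|k|+1$. Stage $k$ has length, frequency and time scales
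$$L_k=\ell^{-k},\qquad N_k=\lambda^k,\qquad t_k=L_kN_k^{-3}=\tau^k,\qquad\tau=\ell^{-1}\lambda^{-3},$$
and small parameters $\varepsilon_k=(L_kN_k)^{-1}$ and $h_k=\varepsilon_k^{1/4}$. In both cases $h_k=\mu^{-|k|}$, where $\mu>1$ is a fixed power of $\lambda$. Hence all these scales are fixed powers of $h_k$. We often drop the index on $h$ and $\varepsilon$.

\medskip For $x=(x',z)\in\mathbb{R}^{n-1}\times\mathbb{R}$ we let $r=|x'|$, $X=(r,z)$, and $JX=(r,-z)$. Let $\kappa=(n-2)/2$. To a function $V(t,X)$ supported in $\{r>0\}$ we associate its \emph{realization at stage $k$},
\begin{equation}\label{Real}
u(t,x)=t_k^{-1/2}(r/L_k)^{-\kappa}\,V\big(t/t_k,J^kX/L_k\big).
\end{equation}
The left-hand side of \eqref{NLS} is then $t_k^{-1}$ times the realization of
\begin{equation}\label{DefP}
P_k(V)=i\partial_tV+\varepsilon_k^3H^2V+gF(V),
\end{equation}
where $H=-\Delta_X+\kappa(\kappa-1)r^{-2}$ and $g=r^{2-n}$.

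A family $(f_k)$ of smooth functions is \emph{moderate} if for each $M$ the norm $\Vert f_k\Vert_{C^M}$ is $O(h_k^{-C_M})$ for some $C_M$. It is \emph{negligible} if $\Vert f_k\Vert_{C^M}=O(h_k^M)$ for all $M$.

The parameters are chosen in the following order: first $\lambda$, then a width $\delta>0$, then $k_0$. In Sections \ref{Sec-Beams} and \ref{Sec-Amp}, implicit constants do not depend on $\lambda$ unless we say so. Afterwards they may depend on $\lambda$ and $\delta$. They never depend on $k$ or on $\alpha\in[0,1]$.

\section{Preliminary results}\label{Sec-Prel}

We sum formal series in the usual way. Suppose that $\Vert f_{l,k}\Vert_{C^M}\le C_{l,M}h_k^{cl-C_M}$ with $c>0$. Choose $l(k)\to\infty$ so slowly that $C_{l,M}\le h_k^{-c/2}$ for $l,M\le l(k)$. Then for all $L$ and $M$,
\begin{equation}\label{Sum}
\Big\Vert\sum_{l\le l(k)}f_{l,k}-\sum_{l\le L}f_{l,k}\Big\Vert_{C^M}\lesssim_{L,M}h_k^{cL-C_M}.
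\end{equation}
In this way a formal solution of a polynomial differential equation with moderate coefficients gives a solution up to a negligible error. The next lemma makes that error flat at one time.

\begin{lemma}\label{Flat}
Let $A_k(\sigma,Y)$, $0\le\sigma\le\sigma_0$, be moderate, and suppose that all the $\partial_\sigma^iA_k(0,\cdot)$ are supported in a compact set $K_0$. Let $\mathcal{P}_k(A)$ be a fixed polynomial, without constant term and with moderate coefficients, in the $Y$-derivatives of $A$ and $\bar A$. Assume that $\partial_\sigma A_k-\mathcal{P}_k(A_k)$ is negligible.

Then, given $\sigma_1>0$, one can add to $A_k$ a negligible family, supported in $[0,\sigma_1]\times K_0$ and vanishing at $\sigma=0$, so that all derivatives of $\partial_\sigma A_k-\mathcal{P}_k(A_k)$ are $O(h_k^M\sigma^M)$ for all $M$.
\end{lemma}

\begin{proof}
The equation $\partial_\sigma A=\mathcal{P}_k(A)$ with data $A_k(0)$ has a formal Taylor series solution in $\sigma$, with coefficients supported in $K_0$. By induction, each coefficient differs from the corresponding one for $A_k$ by a negligible family. The negligible families supported in $K_0$ form a Fr\'echet space, and Borel's theorem holds for functions with values in such a space. It gives a correction that has these differences as Taylor coefficients. The new error is negligible and vanishes to infinite order at $\sigma=0$, and Taylor's formula ends the proof.
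\end{proof}

In case (C) we work on an interval $(0,T]$ with $T\le1$, and we set $t_*=0$, $\rho(t)=t$, $m(t,x)=\langle x\rangle/t$. In case (F) we work on $[T,\infty)$ with $T\ge1$, and we set $t_*=\infty$, $\rho(t)=1/t$, $m=1$. We define
$$\Vert f\Vert_{j,t}=\Vert f\Vert_{H^{3j}}+\Vert m(t)^jf\Vert_{L^2}.$$
Our approximate solutions have small jumps in time, so we allow the error to be a measure in $t$.

\begin{proposition}\label{Pert}
Assume that $\partial_tW=i\Delta^2W+iF(W)+\mathcal{E}$ in Duhamel's sense, and that for all $\beta$, $j$, $M$,
\begin{equation}\label{HypW}
|\partial_x^\beta W|\lesssim_\beta t^{-1/2}m^{|\beta|/3},\qquad
\Big|\int_{t_*}^t\Vert d\mathcal{E}(t')\Vert_{j,t'}\Big|\lesssim_{j,M}\rho(t)^M.
\end{equation}
Then, on a neighborhood of $t_*$ that depends only on the constants in \eqref{HypW}, there is a solution $u=W+w$ of \eqref{NLS} with $\Vert w(t)\Vert_{j,t}\lesssim_{j,M}\rho(t)^M$ for all $j$ and $M$.
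\end{proposition}

\begin{proof}
Interpolation between weighted $L^2$-spaces and Sobolev spaces gives
\begin{equation}\label{Interp}
\Vert m^{i/3}\partial^\beta f\Vert_{L^2}\lesssim\Vert f\Vert_{j,t}\quad\hbox{when }i+|\beta|\le3j.
\end{equation}
Hence multiplication by $W(t)$ has norm $O(t^{-1/2})$ for $\Vert\cdot\Vert_{j,t}$. Next, for $t'$ between $t_*$ and $t$,
$$\Vert e^{i(t-t')\Delta^2}f\Vert_{j,t}\lesssim\Vert f\Vert_{j,t}\le\Vert f\Vert_{j,t'}.$$
This is clear in case (F). In case (C) it follows from \eqref{Interp}, since commuting $x$ with the propagator adds $t-t'$ times an operator of order three, and $t-t'\le t$.

Let $3j>n/2$, so that $\Vert\cdot\Vert_{j,t}$ is an algebra norm. If $w$ and $\tilde w$ have norm at most $t^{-1/2}$, then
$$\Vert F(W+w)-F(W+\tilde w)\Vert_{j,t}\lesssim_jt^{-1}\Vert w-\tilde w\Vert_{j,t}.$$
Besides, $|\int_{t_*}^t\rho(t')^Mdt'/t'|=\rho(t)^M/M$. Therefore, for $M$ large and $T$ close to $t_*$, the map
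$$w\mapsto\int_{t_*}^te^{i(t-t')\Delta^2}\Big(i\big[F(W+w)-F(W)\big]dt'-d\mathcal{E}(t')\Big)$$
is a contraction on the ball $\sup_t\rho^{-M}\Vert w\Vert_{j,t}\le1$. The fixed points obtained with larger $j$ and $M$ coincide with this one near $t_*$, by uniqueness. Since $w$ is bounded, the tame product estimate and Gronwall's lemma propagate their regularity to the whole interval.
\end{proof}

\section{The resonant beams}\label{Sec-Beams}

In this section we define four beams in the variables of one stage. They meet at time $1$. Beams $1$ and $2$ are the pumps, and beam $4$ of stage $k$ is beam $3$ of stage $k-1$.

Let $e$ be the unit vector of polar angle $5^\circ$ in the $(r,z)$-plane. Set $\xi_3=e$, $\xi_4=\lambda^{-1}Je$, and $\xi_0=(\xi_3+\xi_4)/2$. By strict convexity of $\omega$ there is $c_0>0$ such that $\xi_{1,2}=\xi_0\pm c_0\xi_0^\perp$ satisfy
\begin{equation}\label{Res}
\xi_1+\xi_2=\xi_3+\xi_4,\qquad\omega(\xi_1)+\omega(\xi_2)=\omega(\xi_3)+\omega(\xi_4).
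\end{equation}
Let $v_j=\nabla\omega(\xi_j)$. Define $X_*$ by $X_*-\ell^{-1}JX_*=(1-\tau)v_3$, and put
$$Z_j(t)=X_*+(t-1)v_j,\qquad X_j=Z_j(0).$$
These choices give
\begin{equation}\label{MatchZ}
Z_4(t)=\ell JZ_3(\tau t).
\end{equation}

As $\lambda\to\infty$ we have $c_0^2\to2\sqrt2-1$, $v_4\to0$, and $X_*\to v_3=4e$, while $v_{1,2}$ approach $\sqrt2(e\pm c_0e^\perp)$. The limiting polar angles are, up to $0.1^\circ$,
\begin{equation}\label{Angles}
v_1:58.5^\circ,\quad v_2:-48.5^\circ,\quad v_3,X_4:5^\circ,\quad X_1:-31.5^\circ,\quad X_2:41.5^\circ.
\end{equation}
These vectors have positive $r$-component. So do $v_4$ and $X_3=\ell^{-1}JX_*-\tau v_3$. Hence, for $t\ge0$, both $|Z_j(t)|$ and the $r$-component of $Z_j(t)$ are comparable to $1+t$, with constants depending on $\lambda$.

Beam $j$ will be present only during an interval $I_j$. We take $I_1=I_2=[0,\infty)$, and
$$I_3=[2\tau,2),\ I_4=[0,2)\ \hbox{in case (F)},\qquad I_3=[2\tau,\infty),\ I_4=[1/2,2)\ \hbox{in case (C)}.$$
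Let $B_j(t)$ be the disc of center $Z_j(t)$ and radius $\delta_0(1+t)$.

\begin{lemma}\label{Sep}
For $\lambda$ large there is $\delta_0>0$ with the following properties. The discs $B_j(t)$ lie in $\{r\ge\delta_0(1+t)\}$, and they are pairwise disjoint when $|t-1|\ge1/2$. At any time $t$, two discs $L_kJ^kB_j(t/t_k)$ with $t/t_k\in I_j$ are disjoint if they belong to different stages.
\end{lemma}

\begin{proof}
The first two claims follow from the remarks above and from $Z_i-Z_j=(t-1)(v_i-v_j)$. For the last one, by scaling, it suffices to compare $Z_i(t)$, $t\in I_i$, with
$$Z_{k,j}(t)=J^k\big(\ell^{-k}X_j+\lambda^{3k}tv_j\big),\qquad k\ge1,\quad t\in\tau^kI_j,$$
and to prove that $|Z_{k,j}-Z_i|\gtrsim_\lambda|Z_{k,j}|+|Z_i|$.

Suppose first that $i\ne3$, and let $C$ be a large constant. If $\lambda^{3k}t\ge C$, then $j\le3$, and $|Z_{k,j}|\gtrsim\lambda^{3k}t$ exceeds $2|Z_i|$. If $\lambda^{3k}t\le C$, both points are bounded, $Z_i=X_i+O(\lambda^{-3})$, and $|X_i|\simeq1$. When $I_j$ is bounded we have $Z_{k,j}=O(1/\ell)$ and we are done. Otherwise $Z_{k,j}$ lies within $O(1/\ell)$ of the ray spanned by $J^kv_j$. By \eqref{Angles}, $X_i$ is at distance $\gtrsim1$ from this ray unless $(i,j)=(4,3)$. That pair does not occur here, because $I_3$ is unbounded only in case (C), where $t\in I_4$ forces $t\ge1/2$.

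Suppose now that $i=3$. Then $t\ge2\tau$ and $j\le3$. If $k=1$, \eqref{MatchZ} reduces the claim to the separation of $Z_j$ and $Z_4$ at times $\ge2$. If $k\ge2$, then $|Z_{k,j}|\gtrsim\lambda^6t$, which is much larger than $\ell^{-1}+t\gtrsim|Z_3(t)|$.
\end{proof}

We give the beams a small curvature, so that they spread after the crossing.

\begin{lemma}\label{Chirp}
For $\lambda$ large there are positive definite quadratic forms $\varphi_j$ on $\mathbb{R}^2$ such that the phases
$$\theta_j^k(t,X)=\varepsilon_k^{-1}\big(\omega(\xi_j)t-\xi_j\cdot X\big)-h_k^{-1}\varphi_j\big(X-Z_j(t)\big)$$
satisfy $\theta^k_1+\theta^k_2=\theta^k_3+\theta^k_4$ and $\theta_3^{k-1}(\tau t,X)=\theta_4^k(t,\ell JX)$.
\end{lemma}

\begin{proof}
By \eqref{MatchZ}, the second identity holds if $\varphi_4=\ell^{-2}(\ell/\lambda)^{1/4}\varphi_3\circ J$. The factor here tends to $0$ as $\lambda\to\infty$. Consider the positive definite form
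$$Q(\sigma,Y)=\varphi_3(Y-\sigma v_3)+\varphi_4(Y-\sigma v_4)$$
on $\mathbb{R}^3$. The vectors $v_1-v_3$ and $v_2-v_3$ stay independent as $\lambda\to\infty$. So the $Q$-scalar product of $(1,v_1)$ and $(1,v_2)$ takes both signs as $\varphi_3$ ranges over positive definite forms, and we can choose $\varphi_3$ so that it vanishes.

Then $Q=y_1^2+y_2^2+y_3^2$ in coordinates whose first two axes carry $(1,v_1)$ and $(1,v_2)$. The forms $y_2^2+y_3^2/2$ and $y_1^2+y_3^2/2$ can be written as $\varphi_1(Y-\sigma v_1)$ and $\varphi_2(Y-\sigma v_2)$, with $\varphi_1$ and $\varphi_2$ positive definite. With \eqref{Res}, this gives the first identity.
\end{proof}

We drop the index $k$ on the phases. For $\nu\in\mathbb{Z}^2$ we put
$$\theta_\nu=\theta_4+\nu_1(\theta_1-\theta_4)+\nu_2(\theta_2-\theta_4),$$
and we let $\xi_\nu$ and $\omega_\nu$ be the same combinations of the $\xi_j$ and of the $\omega(\xi_j)$. Beams $1,2,3,4$ correspond to the \emph{vertices} $(1,0)$, $(0,1)$, $(1,1)$, $(0,0)$.

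\begin{lemma}\label{NonRes}
For $\lambda$ large, $\omega(\xi_\nu)=\omega_\nu$ only if $\nu$ is a vertex.
\end{lemma}

\begin{proof}
The difference $\omega(\xi_\nu)-\omega_\nu$ tends to infinity with $|\nu|$, uniformly for large $\lambda$. So it suffices to consider $\lambda=\infty$. With $q=(\nu_1+\nu_2)/2$, the equation becomes $(q^2+c_0^2(\nu_1-\nu_2)^2/4)^2=q$. This forces $0\le q\le1$. If $q\in\{0,1\}$ then $\nu_1=\nu_2$, and if $q=1/2$ then $|\nu_1-\nu_2|=1$.
\end{proof}

\section{The amplifier}\label{Sec-Amp}

We now choose the pumps and study their action on a weak signal. Let $D_j=\partial_t+v_j\cdot\nabla$. To leading order the pumps solve, for $0\le t\le2$,
\begin{equation}\label{Pumps}
D_1a_1=ig(|a_1|^2+2|a_2|^2)a_1,\qquad D_2a_2=ig(2|a_1|^2+|a_2|^2)a_2.
\end{equation}
The moduli are freely transported, and the phases follow by integration. Near the crossing we use the coordinates
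$$\sigma=\frac{t-1}{\delta},\qquad Y=\frac{X-Z_4(t)}{\delta}=y_1d+y_2d^\perp,\qquad d=v_3-v_4.$$
Thus $\delta D_4=\partial_\sigma$ and $\delta D_3=\partial_\sigma+\partial_{y_1}$. The pumps move in the $y_2$-direction with speeds $z_1,z_2$, which have nonzero limits as $\lambda\to\infty$.

Let $\chi\in C_c^\infty(-1,1)$ be nonnegative and equal to $1$ on $[-1/2,1/2]$, and let $\Gamma=\ell^{1/4}$. We prescribe
\begin{equation}\label{PumpData}
a_2|_{t=1}=\Big(\frac{\gamma\Gamma}{\delta g(X_*)}\Big)^{1/2}\chi(y_1/R_1)\chi(y_2),\qquad a_1|_{t=1}=e^{i\psi(y_2)}a_2|_{t=1}.
\end{equation}
The number $\gamma\in[0,1]$, the constant $R_1$ and the real smooth function $\psi$ are chosen below. For small $\delta$, $a_j(t)$ is supported in $B_j(t)$.

The linearized equations for beams $3$ and $4$ are
\begin{equation}\label{Lin}
D_3w_3=ig(pw_3+q\bar w_4),\qquad D_4w_4=ig(pw_4+q\bar w_3),
\end{equation}
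where $p=2|a_1|^2+2|a_2|^2$ and $q=2a_1a_2$. The \emph{shape} of $w_j$ at time $t$ is the function $Y\mapsto w_j(t,Z_j(t)+\delta Y)$. We define two antilinear operators.
\begin{itemize}
\item If $(w_3,w_4)$ has shapes $(b,0)$ at time $2\tau$, then $\mathcal{K}b$ is the shape of $w_4$ at time $2$.
\item If $(w_3,w_4)$ has shapes $(0,c)$ at time $2$, then $\mathcal{K}'c$ is the shape of $w_3$ at time $2\tau$.
\end{itemize}
By \eqref{Real} and \eqref{MatchZ}, a shape $c$ of beam $4$ at stage $k$ is seen at stage $k-1$ as the shape $c_*\mathcal{D}c$ of beam $3$, where $\mathcal{D}c(Y)=c(\ell JY)$ and $c_*=\tau^{-1/2}\ell^{-\kappa}$. The passage from stage $k'$ to stage $k$ is therefore described by
$$\mathcal{T}=c_*^{-1}\mathcal{K}'\mathcal{D}^{-1}\ \hbox{in case (F)},\qquad\mathcal{T}=c_*\mathcal{D}\mathcal{K}\ \hbox{in case (C)}.$$

\begin{proposition}\label{Amp}
Let $\lambda$ be large, and let $\delta$ be small depending on $\lambda$. The pumps can be chosen so that
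\begin{equation}\label{Powers}
\Vert\mathcal{T}^i\Vert_{H^j\to H^j}\lesssim_{j,\lambda,\delta}\mu^{3i/2}\quad\hbox{for all }i,j\ge0,
\end{equation}
and so that there is a sequence $(b_k)$, bounded in every $H^j(\mathbb{R}^2)$, with $\mu b_k=\mathcal{T}b_{k'}$ for all $k$ and $\Vert b_k\Vert_{L^2}=1$ for even $k$.
\end{proposition}

We first describe the operators. Adjoints are taken for the scalar product $\mathrm{Re}\int b\bar c$.

\begin{lemma}\label{Kernel}
We have $\mathcal{K}'=-\mathcal{K}^*$ and
\begin{equation}\label{KForm}
\mathcal{K}b(Y)=\int_{\mathbb{R}}K(\zeta,Y)\,\bar b(Y-\zeta d)\,d\zeta.
\end{equation}
Here $K$ is smooth and supported in $\{|\zeta|+|Y|\le R_2\}$, with $R_2$ depending only on $R_1$. The kernel depends continuously in $C^\infty$ on $\gamma$ and on $\delta$, down to $\delta=0$. Moreover $\mathcal{T}^2$ is bounded from $H^j$ to $H^{j+1}$ for every $j\ge0$, and compact on $L^2$.
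\end{lemma}

\begin{proof}
For two solutions of \eqref{Lin}, the quantity $\int(w_3\bar w_3'-\bar w_4w_4')dX$ is constant in time. This gives $\mathcal{K}'=-\mathcal{K}^*$.

Let $A_j$, $j=3,4$, solve $D_jA_j=gp$ with $A_j|_{t=1}=0$. Then $\tilde w_j=e^{-iA_j}w_j$ satisfy
$$(\partial_\sigma+\partial_{y_1})\tilde w_3=\mathfrak{m}\,\overline{\tilde w_4},\qquad\partial_\sigma\tilde w_4=\mathfrak{m}\,\overline{\tilde w_3},\qquad\mathfrak{m}=i\delta gq\,e^{-iA_3-iA_4}.$$
The function $\mathfrak{m}(\sigma,Y)$ is smooth and supported where the pumps overlap, which is a bounded set. Let $\tilde b$ be the incoming shape of $\tilde w_3$. Iterating Duhamel's formula, we find that the outgoing shape of $\tilde w_4$ is
\begin{equation}\label{Dyson}
\sum_{N\ \mathrm{odd}}\int_{\sigma_1<\dots<\sigma_N}\mathfrak{m}(\sigma_N,Y_N)\,\overline{\mathfrak{m}}(\sigma_{N-1},Y_{N-1})\cdots\mathfrak{m}(\sigma_1,Y_1)\,\overline{\tilde b}(Y-\zeta d)\,d\sigma_1\cdots d\sigma_N.
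\end{equation}
Here $\zeta=\sigma_N-\sigma_{N-1}+\dots+\sigma_1\in[\sigma_1,\sigma_N]$, and $Y-Y_i$ is $d$ times the sum of the gaps $\sigma_{l+1}-\sigma_l$ over even $l\ge i$.

Take $\zeta$ and the $N-1$ gaps as variables of integration. The domain becomes $\mathbb{R}\times\mathbb{R}_+^{N-1}$. Integration over the gaps gives a smooth kernel, whose $C^M$-norm is at most $C^N/(N-1)!$ with $C=C(M,\lambda)$. Restoring the factors $e^{\pm iA_j}$, we get \eqref{KForm}. On the rays that meet the support of $\mathfrak{m}$, $p$ vanishes for large $|\sigma|$. So $K$ involves only a bounded region of $(\sigma,Y)$, in which $\delta$ enters through $g(X_*+\delta Y+\delta\sigma v_4)/g(X_*)$. This gives the continuity.

By \eqref{KForm} and integration by parts in $\zeta$, the operators $\mathcal{K}$, $[\nabla,\mathcal{K}]$, $\mathcal{K}(d\cdot\nabla)$ and $(d\cdot\nabla)\mathcal{K}$ are bounded on $H^j$. Hence so is $(Jd\cdot\nabla)\mathcal{D}\mathcal{K}$. Since $d$ and $Jd$ span $\mathbb{R}^2$, it follows that $\mathcal{K}\nabla\mathcal{D}\mathcal{K}$, and then $\nabla\mathcal{K}\mathcal{D}\mathcal{K}$, are bounded on $H^j$. The same argument applies to $\mathcal{K}^*\mathcal{D}^{-1}\mathcal{K}^*$. Functions in the range of $\mathcal{T}$ have a fixed compact support, so $\mathcal{T}^2$ is compact.
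\end{proof}

\begin{proof}[Proof of Proposition \ref{Amp}]
Let $\mathcal{T}_0=\mathcal{K}^*\mathcal{D}^{-1}$, that is,
\begin{equation}\label{T0}
\mathcal{T}_0f(Y)=\int K(\zeta,Y+\zeta d)\,\bar f\big(\ell^{-1}J(Y+\zeta d)\big)\,d\zeta.
\end{equation}
Then $\mathcal{T}=-c_*^{-1}\mathcal{T}_0$ in case (F), and $\mathcal{T}=c_*\ell^{-2}\mathcal{T}_0^*$ in case (C). The function $\mathcal{T}_0f$ depends only on the restriction of $f$ to $B_*=\{|Y|\le R_2/\ell\}$. We bound the spectral radius of $\mathcal{T}_0$ from below when $\gamma=1$.

\medskip\noindent\emph{Step 1: the kernel at $\delta=0$.} Choose $S_0$, independent of $\lambda$, with $|z_j|S_0\ge2$. For $|y_2|\le1$ the pumps vanish when $|\sigma|\ge S_0$. Choose $R_1$, independent of $\lambda$, so large that the pumps do not depend on $y_1$ in the region $|\sigma|\le S_0$, $|y_1|\le2S_0+1$. This is possible because $g$ is constant when $\delta=0$.

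For $Y\in B_*$, only this region enters the computation of $K(\zeta,Y+\zeta d)$. Hence this quantity is a function $K_0(\zeta,y_2)$. Integrating \eqref{Pumps} and the equations for $A_3$ and $A_4$, we find at all the relevant points that
$$\mathfrak{m}=\Gamma\,\mathfrak{m}_0(\sigma,y_2)\exp i\Big(\frac\pi2+\psi(y_2-z_1\sigma)+\Gamma\Psi(\sigma,y_2)\Big),$$
where $\mathfrak{m}_0=2\chi(y_2-z_1\sigma)\chi(y_2-z_2\sigma)$. The real function $\Psi$ is smooth, does not depend on $\psi$, and is bounded in $C^1$ uniformly in $\lambda$. We choose $\psi$ so that
$$\psi(-z_1\sigma)=-\frac\pi2-\Gamma\Psi(\sigma,0)\quad\hbox{for }|\sigma|\le S_0.$$
Then $\mathfrak{m}\ge0$ on $y_2=0$, and $G=\int\mathfrak{m}|_{y_2=0}\,d\sigma$ satisfies $G\simeq\Gamma$. For $|y_2|\lesssim1/\ell$ we have $\int|\mathfrak{m}|d\sigma\le G+O(1)$ and $\int|\partial_{y_2}\mathfrak{m}|d\sigma\lesssim\Gamma^2$. The factors $e^{\pm iA_j}$ at the entrance and at the exit depend only on $y_2$, with derivative $O(\Gamma)$. Thus \eqref{Dyson} gives
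\begin{equation}\label{K0}
\Big|\int K_0(\zeta,0)d\zeta\Big|=\sinh G,\qquad\int|K_0|d\zeta\lesssim e^G,\qquad\int|\partial_{y_2}K_0|d\zeta\lesssim\Gamma^2e^G.
\end{equation}

\noindent\emph{Step 2: an invariant cone.} Let $\mathcal{C}$ be the set of $f\in C^1(B_*)$ with $\sup_{B_*}|\nabla f|\le\Gamma^3|f(0)|$. Since $\ell=\Gamma^4$, any such $f$ satisfies $|f-f(0)|\lesssim|f(0)|/\Gamma$ on $B_*$. By \eqref{T0} and \eqref{K0}, for $\lambda$ large and $f\in\mathcal{C}$,
$$|\mathcal{T}_0f(0)|\ge\tfrac13e^G|f(0)|,\qquad\sup_{B_*}|\nabla\mathcal{T}_0f|\lesssim\Gamma^2e^G|f(0)|.$$
By Lemma \ref{Kernel}, these bounds persist for small $\delta>0$, with $\frac14$ in place of $\frac13$. As $\Gamma$ is large, $\mathcal{T}_0$ preserves $\mathcal{C}$. Iterating from the characteristic function of $B_*$, we see that the spectral radius of $\mathcal{T}_0$ on $L^2$ is at least $e^G/4$. Now $G\gtrsim\lambda^{1/8}$, while $c_*$, $\ell$ and $\mu$ are fixed powers of $\lambda$. So the spectral radius of $\mathcal{T}$ exceeds $\mu$.

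\medskip\noindent\emph{Step 3: the choice of $\gamma$.} The operator $\mathcal{T}^2$ is complex linear, compact, norm continuous in $\gamma$, and zero at $\gamma=0$. The spectral radius is continuous on compact operators, so it equals $\mu^2$ for some $\gamma$. We fix this $\gamma$. Since $\mathcal{T}^{2j}$ maps $L^2$ to $H^j$, \eqref{Powers} follows from Gelfand's formula.

There are also $\phi\in\mathbb{R}$ and $f$ with $\Vert f\Vert_{L^2}=1$ such that $\mathcal{T}^2f=\mu^2e^{i\phi}f$. By Lemma \ref{Kernel}, $f$ belongs to every $H^j$. We take $b_k=e^{-i\phi|k|/2}f$ for even $k$, and $b_k=\mu^{-1}\mathcal{T}b_{k'}$ for odd $k$.
\end{proof}

\section{The crossings}\label{Sec-WKB}

In this section we solve $P_k(V)=0$ on $0\le t\le2$ up to a negligible error, for all stages at once. We first define tubes that will contain the beams at every order of the expansion.

For $i\ne j$, the quantity $\pi_{ij}=|(v_i-v_j)^\perp\cdot(X-Z_i(t))|$ is symmetric in $i$ and $j$. Given symmetric constants $R_{ij}$, let
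$$\Sigma_j=\{(t,X):0\le t\le2,\ \pi_{ij}\le R_{ij}\delta\hbox{ for all }i\ne j\}.$$
The section of $\Sigma_j$ at time $t$ is $Z_j(t)+\delta\Omega_j$ for a compact polygon $\Omega_j$. By construction, \emph{a point that lies in three of the tubes lies in the fourth}.

We take $R_{ij}=R$, except in case (F), where we take $R_{i4}=\ell^2R$. The constant $R$ does not depend on $\lambda$. It is so large that $a_1$ and $a_2$ are supported in $\Sigma_1$ and $\Sigma_2$, and that the range of $\mathcal{T}$ is supported in $\Omega_3$. The polygon $\Omega_3$ lies between two discs centered at $0$ with radii $\simeq R$. The same holds for $\Omega_4$, with radii $\simeq R_{14}$. Hence, for $\lambda$ large,
\begin{equation}\label{Fit}
\ell J\Omega_3\subset\Omega_4\ \hbox{in case (F)},\qquad\Omega_4\subset\ell J\Omega_3\ \hbox{in case (C)}.
\end{equation}
We now fix $\lambda$, and take $\delta$ so small that the sections of $\Sigma_j$ lie well inside $B_j(t)$.

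\begin{proposition}\label{WKB}
For $\alpha\in[0,1]$ there is a moderate family $V_k$ on $[0,2]\times\mathbb{R}^2$, supported in $\bigcup\Sigma_j$, such that $|\partial_X^\beta V_k|\lesssim\varepsilon_k^{-|\beta|}$ and $P_k(V_k)$ is negligible. For $|t-1|\ge1/2$ we have $V_k=\sum_je^{i\theta_j}V_{k,j}$, where $V_{k,j}$ is supported in $\Sigma_j$ and bounded in $C^\infty$. Moreover:
\begin{enumerate}
\item[(a)] the family $V_{k-1,3}(2\tau,X)-c_*V_{k,4}(2,\ell JX)$ is negligible;
\item[(b)] the shape of $V_{k,3}$ at time $1/2$ is $\alpha h_kb_k+O(h_k^2)$;
\item[(c)] in case (F), $V_{k,j}(2)=a_j(2)$ for $j=1,2$, and $V_{k,3}=0$ for $t\ge3/2$;
\item[(d)] in case (C), $V_{k,j}(0)=a_j(0)$ for $j=1,2$, and $V_{k,4}=0$ for $t\le1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{profile} is a trigonometric polynomial $\mathcal{V}=\sum_\nu a_\nu(t,X)e^{i\nu\cdot\vartheta}$ with smooth coefficients. It represents the function $\sum a_\nu e^{i\theta_\nu}$, and $F(\mathcal{V})$ represents $F$ of that function.

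We call $\mathcal{V}$ \emph{admissible} if $a_\nu(t,X)=0$ unless $\nu$ lies in the affine hull of the vertices $j$ for which $(t,X)\in\Sigma_j$. Admissibility is preserved by differential operators acting on the coefficients, and by products $\mathcal{U}\overline{\mathcal{V}}\mathcal{W}$. A line through two vertices contains no other vertex, and a point in three tubes is in the fourth. So, for a vertex $j$, admissibility means exactly that the coefficient of $j$ is supported in $\Sigma_j$. For $|t-1|\ge1/2$ the tubes are disjoint, and only vertices occur.

Write $\theta_\nu=h^{-4}(\omega_\nu t-\xi_\nu\cdot X)-h^{-1}\varphi_\nu(t,X)$, and let $D_\nu=\partial_t+\nabla\omega(\xi_\nu)\cdot\nabla$. Conjugation by $e^{i\theta_\nu}$ turns $i\varepsilon\nabla$ into $\xi_\nu+h^3\nabla\varphi_\nu+ih^4\nabla$. Therefore
\begin{equation}\label{Conj}
e^{-i\theta_\nu}(i\partial_t+\varepsilon^3H^2)e^{i\theta_\nu}=h^{-4}\big(\omega(\xi_\nu)-\omega_\nu\big)+h^{-1}(D_\nu\varphi_\nu)+iD_\nu+hQ_\nu,
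\end{equation}
where $Q_\nu$ is a differential operator with smooth coefficients, polynomial in $h$. At a vertex the first two terms vanish.

We look for a formal solution $\sum_lh_k^l\mathcal{V}_{l,k}$ with admissible terms. For each $l$, the profiles $\mathcal{V}_{l,k}$ will have bounded degree and be bounded in $C^\infty$. We start with $\mathcal{V}_0=a_1e^{i\vartheta_1}+a_2e^{i\vartheta_2}$, which solves the equations of order $h^0$ at the vertices by \eqref{Pumps}. Let $l\ge1$, and assume that the terms of lower order are known at all stages.

If $\nu$ is not a vertex, the equation of order $h^{l-4}$ determines the coefficient of $\nu$ in $\mathcal{V}_{l,k}$, by \eqref{Conj} and Lemma \ref{NonRes}. This coefficient is zero for $l\le3$.

Let $\mathcal{W}$ be the part of $\mathcal{V}_{l,k}$ carried by the vertices, with coefficients $w_j$. The equations of order $h^l$ are
\begin{equation}\label{Hier}
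iD_jw_j+g\big[2|\mathcal{V}_0|^2\mathcal{W}+\mathcal{V}_0^2\overline{\mathcal{W}}\big]_j=s_j,\qquad j=1,\dots,4,
\end{equation}
where $s_j$ is known and supported in $\Sigma_j$. This linear system splits into a system for $(w_1,w_2)$ and the system \eqref{Lin}, with sources, for $(w_3,w_4)$. When $l=1$ we have $s_3=s_4=0$. By Picard iteration, admissible data give admissible solutions. The four equations are decoupled for $|t-1|\ge1/2$.

It remains to choose the data. Let $b_{l,k}$ denote the shape of $w_3$ at time $2\tau$.
\begin{itemize}
\item In case (F), we set $w_1=w_2=w_3=0$ at $t=2$, and give $w_4$ the shape $\mu^{-l}c_*^{-1}\mathcal{D}^{-1}b_{l,k-1}$ at that time, as required by (a).
\item In case (C), we set $w_1=w_2=w_4=0$ at $t=0$, and prescribe $b_{l,k}$. Condition (a) requires that $\mu^lb_{l,k-1}$ be the image under $c_*\mathcal{D}$ of the shape of $w_4$ at time $2$.
\end{itemize}
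In both cases these conditions amount to a recurrence
\begin{equation}\label{Rec}
\mu^lb_{l,k}=\mathcal{T}b_{l,k'}+f_{l,k},
\end{equation}
where $f_{l,k}$ comes from the sources. It is bounded in $C^\infty$, and it vanishes for $l=1$. By \eqref{Fit}, it is supported in $\Omega_3$, and the data above are admissible as soon as the $b_{l,k}$ are supported in $\Omega_3$.

For $l=1$ we solve \eqref{Rec} by $b_{1,k}=\alpha b_k$. For $l\ge2$ we take
$$b_{l,k}=\mu^{-l}f_{l,k}+\mu^{-2l}\mathcal{T}f_{l,k'}+\mu^{-3l}\mathcal{T}^2f_{l,k''}+\cdots.$$
By \eqref{Powers} this converges in every $H^j$, uniformly in $k$. The induction is complete.

We sum the series of profiles as in \eqref{Sum}, with norms taken in the variables $(t,X,\vartheta)$, and let $V_k$ be the function represented by the sum. Properties (a) and (b) hold by construction. The vanishing of $V_{k,3}$ in (c) and of $V_{k,4}$ in (d) holds order by order, since an isolated beam with zero data has zero sources.
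\end{proof}

In case (C) we make one correction. We apply Lemma \ref{Flat} to the two pumps on $0\le t\le1/2$, with $\sigma=t$. The initial data do not change, and the supports remain in $B_1(t)\cup B_2(t)$. The error produced by the pumps becomes $O(h_k^Mt^M)$ for all $M$, together with its derivatives.

\section{The outgoing beams}\label{Sec-Out}

After time $2$ the beams are isolated, but we have to follow them for all times. This is where their curvature is used. We put $\mathfrak{r}(t)=1+h^3(t-2)$.

\begin{proposition}\label{Out}
Let $j\in\{1,2,3\}$. There is a smooth function $V^{out}_{k,j}$ on $[2,\infty)\times\mathbb{R}^2$, equal to $e^{i\theta_j}V_{k,j}$ at $t=2$ and supported in $\{|X-Z_j(t)|\le C\delta\mathfrak{r}\}$, with $C$ independent of $\delta$, such that
\begin{equation}\label{OutBound}
\mathfrak{r}\,\Vert\partial^\beta_XV^{out}_{k,j}(t)\Vert_{L^\infty}+\Vert\partial^\beta_XV^{out}_{k,j}(t)\Vert_{L^2}\lesssim\varepsilon_k^{-|\beta|}
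\end{equation}
and $\Vert P_k(V^{out}_{k,j})(t)\Vert_{H^M}\lesssim h_k^Mt^{-M}$ for all $M$.
\end{proposition}

\begin{proof}
Let $S$ solve $\partial_tS+\omega(\nabla S)=0$ with $S(2)=-\varepsilon\theta_j(2)$. The ray issued from $Z_j(2)+Y$ carries the frequency $\xi_j+h^3\nabla\varphi_j(Y)$. Its position $X(t,Y)$ satisfies
$$\frac{X-Z_j(t)}{\mathfrak{r}}=\frac1{\mathfrak{r}}\,Y+\Big(1-\frac1{\mathfrak{r}}\Big)E(Y),\qquad E(Y)=\frac{\nabla\omega(\xi_j+h^3\nabla\varphi_j(Y))-v_j}{h^3}.$$
Up to $O(h^3)$, $E$ is the linear map $\nabla^2\omega(\xi_j)\nabla^2\varphi_j$, whose eigenvalues are positive. So, for $h$ small, the right-hand side is a diffeomorphism of a fixed disc onto its image, with bounds uniform in $t\ge2$. In particular $S$ exists for all $t\ge2$, the Jacobian $\mathcal{J}=\det\partial_YX$ is $\simeq\mathfrak{r}^2$, and $\nabla_X$ is $\mathfrak{r}^{-1}$ times a smooth matrix applied to $\nabla_Y$. Also $r\simeq t\ge\mathfrak{r}$ on the relevant rays.

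We write $V^{out}_{k,j}=e^{-iS/\varepsilon}\mathcal{J}^{-1/2}A(t,Y)$. In the linear part of $P_k$, the terms of order $\varepsilon^{-1}$ cancel, and those of order $1$ give $i\partial_tA$. Every other term contains a factor $\varepsilon$, together with either $r^{-2}$ or two derivatives falling on the amplitude or on $\nabla S$. The equation becomes
\begin{equation}\label{EqA}
i\partial_tA+\mathcal{L}A+\mathcal{G}|A|^2A=0,\qquad\mathcal{G}=g/\mathcal{J}.
\end{equation}
Here $\mathcal{L}$ is a differential operator in $Y$ with coefficients $O(h^4\mathfrak{r}^{-2})$, and $\mathcal{G}=O(t^{-1}\mathfrak{r}^{-2})$ because $n\ge3$. The same bounds hold for all $Y$-derivatives. Note that
\begin{equation}\label{Ints}
\int_2^\infty h^4\mathfrak{r}^{-2}dt=h,\qquad\int_2^\infty t^{-1}\mathfrak{r}^{-2}dt\lesssim|\log h|.
\end{equation}
Let $\sigma=1/t\in[0,1/2]$. Then $\mathfrak{r}/t=\sigma+h^3(1-2\sigma)$, and $r/t$ is smooth in $(\sigma,Y)$ and bounded below. Hence the coefficients of $t^2\mathcal{L}$ and $t^2\mathcal{G}$ are moderate functions of $(\sigma,Y)$. In the variable $\sigma$, \eqref{EqA} has the form considered in Lemma \ref{Flat}.

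Let $a=A(2)$ be the given data. Set $A=e^{i\Theta}B$, where $\Theta=|a|^2\int_2^t\mathcal{G}$. Then
$$i\partial_tB+\mathcal{G}(|B|^2-|a|^2)B=-e^{-i\Theta}\mathcal{L}e^{i\Theta}B.$$
We solve this formally by $B=\sum_{l\ge0}B_l$, with $B_0=a$ and, for $l\ge1$, $B_l(2)=0$ and
$$i\partial_tB_l+2\mathcal{G}a\,\mathrm{Re}(\bar aB_l)=-e^{-i\Theta}\mathcal{L}e^{i\Theta}B_{l-1}-\mathcal{G}\sum_{\substack{l_1+l_2+l_3=l\\ l_1,l_2,l_3<l}}B_{l_1}\bar B_{l_2}B_{l_3}.$$
The real linear map $\mathcal{N}B=2ia\,\mathrm{Re}(\bar aB)$ satisfies $\mathcal{N}^2=0$. So the propagator of the homogeneous equation is $1+(\int\mathcal{G})\mathcal{N}$, which is $O(|\log h|)$ together with its $Y$-derivatives.

By \eqref{Ints} and induction, $B_l$ is supported in the support of $a$, and $|\partial_Y^\beta B_l|\lesssim h^l|\log h|^{C_{l,\beta}}$. By the equation, each derivative in $\sigma$ costs at most a fixed power of $1/h$, independent of $l$. We sum the series as in \eqref{Sum}, with $c=1/2$, and apply Lemma \ref{Flat} at $\sigma=0$. The resulting $A$ is bounded, its $Y$-derivatives are bounded by powers of $|\log h|$, and it solves \eqref{EqA} up to $O(h^Mt^{-M})$ in $C^M$ for all $M$. Returning to the variable $X$ ends the proof.
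\end{proof}

For $\delta$ small, $V^{out}_{k,j}(t)$ is supported in $B_j(t)$. In case (F), by Proposition \ref{WKB}(c), we take $V_{k,3}^{out}=0$, and we choose $V_{k,1}^{out}$ and $V_{k,2}^{out}$ independently of $\alpha$.

\section{Non-uniqueness for final states and for initial data}\label{Sec-Proof}

Consider the function equal to $V_k$ for $0\le t<2$, with beam $3$ deleted for $t<2\tau$, and equal to $\sum_{j\le3}V^{out}_{k,j}$ for $t\ge2$. Let $U_k^\alpha$ be its realization \eqref{Real} at stage $k$, and let $U^\alpha=\sum_kU^\alpha_k$.

\begin{proposition}\label{Approx}
The function $U^\alpha$ satisfies the hypotheses of Proposition \ref{Pert}, uniformly in $\alpha$. For some $c>0$,
\begin{equation}\label{Size}
\sup_t\Vert U_k^\alpha(t)\Vert_{H^s}+\int_0^\infty\Vert F(U_k^\alpha)\Vert_{H^s}dt\lesssim\lambda^{-c|k|},
\end{equation}
where $s\ge0$ is arbitrary in case (F).
\end{proposition}

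\begin{proof}
By Lemma \ref{Sep}, the $U_k^\alpha(t)$ have disjoint supports, so $F(U^\alpha)=\sum F(U_k^\alpha)$. On the support of $U_k^\alpha(t)$ we have $|x|\simeq r\simeq L_k+N_k^3t$. By Propositions \ref{WKB} and \ref{Out},
\begin{equation}\label{UBound}
|\partial^\beta U_k^\alpha|\lesssim\frac{t_k^{-1/2}N_k^{|\beta|}}{(1+t/t_k)^{\kappa}(1+h_k^3t/t_k)},\qquad
\Vert\partial^\beta U_k^\alpha(t)\Vert_{L^2}\lesssim L_k^{\frac{n-1}2}N_k^{\frac32+|\beta|}.
\end{equation}
We have $\kappa\ge1/2$. Also $N_k\le1$ in case (F), and $N_k^3\lesssim|x|/t$ on the support in case (C). This gives the first bound in \eqref{HypW}.

By \eqref{UBound}, the $H^s$-norm of $U_k^\alpha$ is $O(\lambda^{-|k|/4})$ in case (F). In case (C) it is $O(\lambda^{k(s-s_c+\eta(n-1)/2)})$, which is $O(\lambda^{-k(s_c-s)/2})$. For $\beta=0$, the square of the pointwise bound in \eqref{UBound} has time integral $O(|k|)$. So \eqref{Size} follows from the Leibniz rule and interpolation.

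The error $\mathcal{E}$ has two parts. The first consists of jumps at the times $2t_k$, where beam $4$ of stage $k$ is replaced by beam $3$ of stage $k-1$. By Lemma \ref{Chirp} and Proposition \ref{WKB}(a), these jumps are $O(h_k^M)$ for all $M$, in all the norms $\Vert\cdot\Vert_{j,2t_k}$.

The second part comes from $P_k$. For all $j$ and $M$, the contribution of stage $k$ has norm $O(h_k^M(1+t/t_k)^{-M})$ in case (F). In case (C) it has norm $O(h_k^M\min(1,t/t_k)^M)$, thanks to the correction made at the end of Section \ref{Sec-WKB}. Since $t_k$ is a fixed power of $h_k$, summing over $k$ gives the second bound in \eqref{HypW}.
\end{proof}

By Proposition \ref{WKB}(b), if $\alpha\ne\alpha'$, then for even $k$ with $|k|$ large,
\begin{equation}\label{Diff}
\Vert(U^\alpha-U^{\alpha'})(t_k/2)\Vert_{L^2}\gtrsim|\alpha-\alpha'|\,h_kL_k^{\frac{n-1}2}N_k^{\frac32}\gtrsim|\alpha-\alpha'|\,\rho(t_k)^{C}
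\end{equation}
for a fixed $C$. The corrections $w$ of Proposition \ref{Pert} are $O(\rho^M)$ for every $M$, so they cannot cancel this difference. To get density, it remains to add a background wave that avoids the beams.

\begin{proof}[Proof of Theorem \ref{ThmF}]
Let $\mathcal{Z}\subset\mathbb{R}^3$ be the set of $x$ such that $(r,z)$ is parallel to one of the vectors $X_j$ or $JX_j$. It is a closed cone of measure zero, symmetric under $x\mapsto-x$, and it depends only on $\lambda$. The functions $\phi$ with $\hat\phi\in C_c^\infty(\mathbb{R}^3\setminus\mathcal{Z})$ are dense in $H^2$. We fix such a $\phi$.

By stationary phase, $e^{it\Delta^2}\phi=t^{-3/2}e^{-iS}A_0(x/t)+o(1)$ in $H^2$. Here $A_0\in C_c^\infty(\mathbb{R}^3\setminus\mathcal{Z})$, and $S=3t(|x|/4t)^{4/3}$ solves $\partial_tS+\omega(\nabla S)=0$. For
$$\Phi=t^{-3/2}e^{-iS}A(1/t,x/t),$$
the computation that led to \eqref{EqA} turns \eqref{NLS} into $i\partial_\sigma A=\tilde{\mathcal{L}}A+\sigma|A|^2A$, where $\tilde{\mathcal{L}}$ has coefficients that are smooth up to $\sigma=0$. By Borel's theorem there is a smooth $A$, with $A(0)=A_0$ and with the same spatial support, which solves this equation to infinite order at $\sigma=0$. Then $\Phi$ solves \eqref{NLS} up to $O(t^{-M})$ in $H^M$ for all $M$, and $|\partial^\beta\Phi|\lesssim t^{-3/2}$.

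On the support of $U_k^\alpha(t)$ we have $X=L_kJ^k(X_j+O(\delta))+O(N_k^3t)$ for some $j$. On the support of $\Phi(t)$ we have $|x|\gtrsim_\phi t$, and the direction of $x$ stays away from $\mathcal{Z}$. Since $N_k\to0$, these supports are disjoint when $\delta$ is small and $k_0$ is large. So Proposition \ref{Pert} applies to $W=\Phi+U^\alpha$.

We obtain solutions $u^\alpha=\Phi+U^\alpha+w^\alpha$ on $[T,\infty)$, with values in every $H^j$. They are distinct by \eqref{Diff}. They extend to $\mathbb{R}$ with the same regularity, since mass and energy control the $L^\infty$-norm when $n=3$. By \eqref{Size}, $F(u^\alpha)\in L^1([T,\infty),H^2)$, so $u^\alpha$ satisfies \eqref{Scat} for some final state.

This final state does not depend on $\alpha$. Indeed $U_k^\alpha(t)$ is independent of $\alpha$ for $t\ge2t_k$, so that
$$\Vert u^\alpha(t)-u^{\alpha'}(t)\Vert_{H^2}\lesssim t^{-1}+\sum_{2t_k>t}\lambda^{-c|k|}\to0\quad\hbox{as }t\to+\infty.$$
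Finally, the common final state $u^+$ satisfies $\Vert u^+-\phi\Vert_{H^2}\lesssim\lambda^{-ck_0}$. Since $k_0$ can be arbitrarily large, Theorem \ref{ThmF} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Let $\phi\in C_c^\infty(\mathbb{R}^n)$. All the beams lie in a set $\{r\ge c_1|x|\}$ with $c_1>0$. After a translation along the $z$-axis, we may assume that the support of $\phi$ is disjoint from this set.

Let $\Phi$ be the local solution of \eqref{NLS} with data $\phi$. It is smooth in time with values in the Schwartz class, and its time derivatives at $t=0$ are supported in the support of $\phi$. Let $\chi_1\in C_c^\infty$ equal $1$ on that support and vanish on the beams. Then $(1-\chi_1)\Phi=O(t^M)$ in the Schwartz class, for all $M$.

Every term of $F(\Phi+U^\alpha)-F(\Phi)-F(U^\alpha)$ contains both $\Phi$ and $U^\alpha$, and in such a term $\Phi$ can be replaced by $(1-\chi_1)\Phi$. By \eqref{Interp}, this expression is $O(t^M)$ in all the norms $\Vert\cdot\Vert_{j,t}$. So Proposition \ref{Pert} applies to $W=\Phi+U^\alpha$, and gives solutions $u^\alpha$ on a common interval $(0,T]$, with $\Vert u^\alpha(t)\Vert_{L^\infty}\lesssim t^{-1/2}$.

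By \eqref{Size}, $F(u^\alpha)\in L^1([0,T],H^s)$ and $u^\alpha\in C([0,T],H^s)$. By Proposition \ref{WKB}(d), the initial value
$$u_0=\phi+\sum_{k\ge k_0}U_k^\alpha(0)$$
does not depend on $\alpha$. It is within $O(\lambda^{-ck_0})$ of $\phi$ in $H^s$, which gives density. By \eqref{Diff}, no two of the solutions agree near $t=0$.

For $t>0$ the sum $U^\alpha$ is locally finite, because $|x|\gtrsim N_k^3t$ on the support of $U_k^\alpha$. Hence all space derivatives of $u^\alpha$ are locally bounded, and the equation shows that $u^\alpha$ is smooth. On each interval $[t_0,T]$ with $t_0>0$ the solution is bounded. The usual regularization argument then gives conservation of mass on that interval, and of energy if $s\ge2$. Conservation of mass extends to $t=0$ by continuity.

Finally let $n\ge9$ and $s\ge2$. Since $t_k^{-1}=\varepsilon_kN_k^4\le N_k^4$, \eqref{UBound} gives
$$\Vert U_k^\alpha(t)\Vert_{L^4}^4\lesssim N_k^4\Vert U_k^\alpha(t)\Vert_{L^2}^2\lesssim\lambda^{-2ck}.$$
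So the series defining $U^\alpha$ converges uniformly in $L^4$. It follows that $u_0$ is close to $\phi$ in $L^4$, and that $u^\alpha$ is continuous in $L^4$ up to $t=0$. The energy of $u^\alpha(t)$ therefore equals that of $u_0$, and Theorem \ref{ThmC} is proved.
\end{proof}

\end{document}
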